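\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\slope}{\operatorname{sl}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

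\title{Free rational points and critical zoom in flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a flag variety over $\Q$, we show that the rational points that are free in the sense of Peyre equidistribute in shrinking balls around every real point, and we find the critical zoom factor at each point. This establishes, in any rank, a corrected form of a conjecture of Huang and de Saxcé. It follows from a Manin--Peyre formula that is uniform over all twisted heights. We also solve the local distribution problem of Pagelot and Huang for flag varieties: around a rational point, the zooming measures of the big cell converge at the critical zoom factor, and we compute their limit.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection*{From global to local distribution}

Let $X=G/P$ be the quotient of a connected semisimple $\Q$-group by a proper parabolic $\Q$-subgroup. Write $n$ for its dimension and $r$ for the rank of its Picard group. By Franke, Manin and Tschinkel \cite{FMT}, the number of rational points of anticanonical height at most $e^t$ is asymptotic to $c_Xe^tt^{r-1}$, and these points equidistribute in $X(\R)$; see \cite{Peyre95,MSG}. The local problem, which goes back to Pagelot \cite{Pagelot}, asks what they look like in a ball of radius $e^{-\tau t}$ around a point $x$. Huang and de Saxcé \cite{HS} proved equidistribution for generic $x$, in the full range of $\tau$ when $r=1$, and for small $\tau$ with all heights controlled when $r>1$.

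Two central questions concern the other points. Both involve the \emph{essential exponent} $\beta_{\rm ess}(x)$, the supremum of those $\beta$ for which the rational points $v$ with $\operatorname{d}(x,v)\le H(v)^{-\beta}$ are Zariski dense.

The first question is to find the zoom factors $\tau$ for which equidistribution holds at \emph{every} real point. It is conjectured in \cite[\S4]{HS}, at least for $r=1$, that the threshold is the essential exponent of a rational point. This is known for projective spaces and for quadrics \cite{HSS}. For Grassmannians, Di \cite{Di} has results that are uniform in $x$ in a restricted range. As the example below shows, the conjecture cannot hold in general unless some accumulating points are discarded.

The second question is what happens at a rational point when $\tau$ \emph{equals} the essential exponent. Huang \cite[\S1.1]{Huang3} proposed a local version of the Batyrev--Manin--Peyre principle, according to which a limit measure exists once accumulating points are removed. Such limits were found by Pagelot for the projective line and for toric del Pezzo surfaces of degree at least $7$, and by Huang for further toric surfaces \cite{Huang1,Huang3}.

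Huang also suggested \cite[\S1.2]{Huang3} that Peyre's notion of freeness \cite{Peyre17,Peyre21} might tell which points to discard in local problems. We show that freeness gives a complete answer to the first question. We also answer the second, for all flag varieties.

\subsection*{Zooming measures and free points}

Precise conventions are given in Section~\ref{sec:heights}. The variety $X$ comes with fundamental representations $V_\alpha$, indexed by a set $I$ of cardinality $r$, and with lattices $\Lambda_\alpha\subset V_\alpha$. A rational point $v$ determines primitive vectors $\pm\mathbf v_\alpha\in\Lambda_\alpha$. On $\fa=\R^I$ we use the sup norm, the coordinatewise order, and the notation $\fl y=\min_\alpha y_\alpha$. For $g\in G(\R)$ set
\[
\bh_g(v)=\big(\log\|g\mathbf v_\alpha\|\big)_{\alpha\in I},
\qquad
\sigma(g)=\Big(-\log\min_{\psi\in\Lambda_\alpha^*\setminus\{0\}}\|g\psi\|\Big)_{\alpha\in I}.
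\]
Thus $\bh_g$ is the multiheight twisted by $g$, and $\sigma(g)$ measures how skew the lattices $g\Lambda_\alpha$ are. We put $\bh=\bh_1$. The anticanonical height is $H=e^{\varrho(\bh)}$, for a linear form $\varrho(y)=\sum n_\alpha y_\alpha$ with $n_\alpha>0$.

The cotangent space at $v$ is the annihilator $\fp_v^\perp\subset\fg^*$ of the stabilizer of $v$. The \emph{slope} of $v$ is
\[
\slope_g(v)=\log\min\big\{\|g\xi\|\ :\ \xi\in\fg_\Z^*\cap\fp_v^\perp,\ \xi\neq0\big\}.
\]
Up to a bounded quantity, this is the minimal slope of the tangent lattice, which Peyre uses to measure freeness.

We zoom as in \cite{HS}. Let $K$ be a maximal compact subgroup of $G(\R)$, and for each $x\in X(\R)$ choose $k_x\in K$ with $x=k_xP$. Let $\fu^-$ be the nilradical opposite to $P$, and let $p_x\colon\mathcal U_x\to\fu^-\simeq T_xX$ be the inverse of $Z\mapsto k_xe^ZP$. Let $Y$ be the element of $\fa$ on which the simple roots in $I$ take the value $1$. Put $a_s=e^{-sY}$ and $a_s\cdot Z=\Ad(a_s)Z$. Up to constants, the Carnot--Carathéodory ball of radius $e^{-s}$ around $x$ is $\{\|a_s\cdot p_x(v)\|\le1\}$.

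\begin{definition}[Free zooming measures]
The slope of $v$ at scale $e^{-s}$ is $\slope(v,s)=\slope_{a_sk_v^{-1}}(v)$. For $x\in X(\R)$ and $\tau,t>0$, set
\[
\mu^{\rm free}_{x,\tau,t}=\sum_{\substack{v\in X(\Q)\cap\,\mathcal U_x\\ H(v)\le e^t,\ \slope(v,\tau t)\ge\sqrt t}}\delta_{a_{\tau t}\cdot p_x(v)}.
\]
\end{definition}

The freeness condition does not involve $x$. When $\fu^-$ is abelian, $a_s$ is the homothety of ratio $e^s$ and $\slope(v,s)=\slope_1(v)-s$.

\subsection*{Main results}

Let $-Y^*_\alpha$ be the least eigenvalue of $Y$ on $V_\alpha$, and define
\[
S_x(s)=sY+\sigma(a_sk_x^{-1}),\qquad
\frac1{\tau(x)}=\limsup_{s\to+\infty}\frac{\varrho(S_x(s))}{s},\qquad
\frac1{\tau_X}=\varrho(Y+Y^*).
\]

\begin{theorem}[Local distribution at every point]\label{th:local}
Let $X$ be any flag variety over $\Q$, and let $x\in X(\R)$.
\begin{enumerate}
\item If $0<\tau<\tau(x)$, then for all $f\in\mathcal C_c(T_xX)$, as $t\to+\infty$,
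\[
\mu^{\rm free}_{x,\tau,t}(f)=c_X\,e^{t-\tau t\varrho(Y)}\big(t-\varrho(S_x(\tau t))\big)^{r-1}\Big(\int f\,dZ+o(1)\Big).
\]
\item If $\tau>\tau(x)$, there is a sequence $t_j\to+\infty$ such that every compact set has $\mu^{\rm free}_{x,\tau,t_j}$-measure zero for large $j$.
\item One has $\tau_X\le\tau(x)\le1/\varrho(Y)$, and (1) is uniform in $x$ when $\tau<\tau_X$. If $x$ is rational, then $\tau(x)=\tau_X=\beta_{\rm ess}(x)$, for the Carnot--Carathéodory distance.
\end{enumerate}
\end{theorem}

When $r=1$, the main term is exactly the one predicted by the global count of all rational points. Theorem~\ref{th:local} is a consequence of a counting formula that holds for every twisted height. Let $\mu_X$ be the $K$-invariant probability measure on $X(\R)$, and put $d\hat\mu=d\mu_X(x)\,e^{\varrho(z)}dz$ on $X(\R)\times\fa$. Let $\Lip_R$ be the space of Lipschitz functions on $X(\R)\times\fa$ supported in $\{|z|\le R\}$. The norm $\|\phi\|$ is the sum of the sup norm and the Lipschitz constant.

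\begin{theorem}[Uniform Manin--Peyre formula]\label{th:twisted}
There are constants $\kappa,\delta,C>0$ such that, for every $g\in G(\R)$:
\begin{enumerate}
\item every $v\in X(\Q)$ with $\slope_g(v)\ge0$ satisfies $\fl{\bh_g(v)-\sigma(g)}\ge-C$;
\item for all $y\in\fa$, $M\ge0$ and $\phi\in\Lip_R$,
\[
e^{-\varrho(y)}\sum_{\substack{v\in X(\Q)\\ \slope_g(v)\ge M}}\phi\big(gv,\bh_g(v)-y\big)=\kappa\int\phi\,d\hat\mu+O_R(\|\phi\|\,\mathcal E),
\]
where $\mathcal E=\min\big(1,e^{CM-\delta\fl{y-\sigma(g)}}\big)+(1+|y|)^Ce^{-M}$.
\end{enumerate}
The implied constant does not depend on $g$.
\end{theorem}

By (1), one may replace $\sigma(g)$ in $\mathcal E$ by the height of any point of non-negative slope. So a single free point forces the free points of slightly larger height to equidistribute, however skew the lattice.

The closest earlier results are those of Thunder \cite[Theorems 3 and 5]{Thunder} and Kim \cite{Kim} for $\operatorname{SL}_d$. Thunder counts the subspaces and flags in general position with respect to the successive minima of a lattice. Kim counts all subspaces, with error terms that can exceed the main term for skew lattices. For the standard height on a Grassmannian, freeness was studied by Browning, Horesh and Wilsch \cite{BHW}.

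We turn to the second question. Here we use the Riemannian distance and zoom by homotheties, as Pagelot and Huang do. Let $x\in X(\Q)$, let $B$ be a minimal parabolic $\Q$-subgroup fixing $x$, and let $X_B$ be its open orbit. The complement of $X_B$ is a union of Schubert divisors indexed by $I$. Let $\bd=(d_\alpha)$ be their multiplicities at $x$, and let $F_\alpha$ be the equations of their tangent cones, normalized in \S\ref{ss:tangent}. For a linear form $\chi(y)=\sum\chi_\alpha y_\alpha$ with $\chi_\alpha>0$, put $H_\chi=e^{\chi(\bh)}$, $F^\chi=\prod|F_\alpha|^{\chi_\alpha}$ and
\[
\lambda_{x,\tau,t}=\sum_{\substack{v\in X_B(\Q)\cap\,\mathcal U_x\\ H_\chi(v)\le e^t}}\delta_{e^{\tau t}p_x(v)}.
\]

\begin{theorem}[Critical zoom at a rational point]\label{th:critical}
The essential exponent of $x$ for $H_\chi$ and the Riemannian distance is $\tau_c=1/\chi(\bd)$.
\begin{enumerate}
\item The measures $e^{-\tau_ct(\varrho(\bd)-n)}\lambda_{x,\tau_c,t}$ converge vaguely to a non-zero Radon measure $\lambda_x$ on $T_xX$. It is given by \eqref{eq:limit}, and it vanishes on $\{F^\chi<1\}$.
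\item If $\chi=\varrho$ and $0<\tau<\tau_c$, then for all $f\in\mathcal C_c(T_xX)$,
\[
\lambda_{x,\tau,t}(f)=c_X\,e^{t(1-n\tau)}\,t^{r-1}\Big(1-\frac\tau{\tau_c}\Big)^{r-1}\Big(\int f\,dZ+o(1)\Big).
\]
\end{enumerate}
\end{theorem}

For the anticanonical height, the order of growth in (1) is $(e^t)^{1-n\tau_c}$. This is the power predicted in \cite[\S1.1]{Huang3}, and no logarithmic factor appears.

\subsection*{Examples}

\subsubsection*{Grassmannians}
On $\operatorname{Gr}_{l,d}$, measure zoom factors with the Plücker height. A subspace $v$ is free at scale $\varepsilon$ when the product of the first minima of $v\cap\Z^d$ and $v^\perp\cap\Z^d$ is somewhat larger than $1/\varepsilon$. Since $Y+Y^*=\min(l,d-l)$, Theorem~\ref{th:local} gives the threshold $1/\min(l,d-l)$ conjectured in \cite{HS}.

Some points must be discarded. In $\operatorname{Gr}_{2,5}$, let $x$ be a rational plane. The planes containing a fixed rational line of $x$ form a $\mathbb P^3$ through $x$. It has $\gtrsim e^{(4-3\tau)t}$ points of height at most $e^t$ within $e^{-\tau t}$ of $x$. For $1/3<\tau<1/2$, this exceeds the expected total $e^{(5-6\tau)t}$.

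\subsubsection*{Two critical measures}
On $\operatorname{Gr}_{l,2l}$, take $x$ to be a coordinate subspace. Then $T_xX$ is the space of $l\times l$ matrices, and with the standard Lebesgue measure
\[
d\lambda_x=\#\big\{A\in\mathrm M_l(\Q/\Z)\ :\ [A\Z^l+\Z^l:\Z^l]\le|\det Z|\big\}\,\frac{dZ}{|\det Z|^{2l}}.
\]
The case $l=1$ is Pagelot's. For complete flags in $\Q^3$, one finds $\bd=(1,1)$, and $\lambda_x$ is carried by countably many lines.

\medskip

We now outline the proofs. The method of \cite{HS} needs $g\Gamma$ to stay low in $G(\R)/\Gamma$. For arbitrary $g$, reduction theory provides a minimal rational parabolic subgroup whose unipotent radical is not expanded by $g$. Rational points are periodic under the integer points of this radical. On the big Schubert cell, periodicity turns global equidistribution into a statement that is uniform in $g$.

The small cells may contain far too many points. Our key estimate bounds the sum, over the rational points of a cell, of the covolumes of the tangent lattices of that cell by an adelic volume. A cell can therefore carry many points only if they have short conormal vectors, that is, only if they are not free.

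At the critical zoom, only finitely many periodic families of points are visible. We describe each of them through the equidistribution of polynomial curves in nilmanifolds.

\section{Heights, slopes and counting on a flag variety}\label{sec:heights}

Without changing $X$, we assume that $G$ is simply connected and that $P$ contains no $\Q$-simple factor of $G$. Then $G(\R)$ has no compact factor. Implied constants depend on the data fixed in this section. The letters $c,C,\delta$ denote positive constants that may change from line to line.

\subsection{Representations and heights}

Fix a maximal $\Q$-split torus in $P$ and a basis of the relative root system for which $P$ is standard. Let $I$ be the set of simple roots that are not roots of the Levi factor of $P$. The fundamental weights $\varpi_\alpha$, $\alpha\in I$, form a basis of the $\Q$-characters of $P$. Each is the highest weight of an absolutely irreducible $\Q$-representation $V_\alpha$ with a $P$-stable rational line \cite[\S12]{BT}. We use the $\varpi_\alpha$ to identify the Lie algebra of the split center of the Levi factor with $\fa=\R^I$. The form $\varrho$ is the sum of the roots in the unipotent radical of $P$, with multiplicities.

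Fix rational lattices $\Lambda_\alpha\subset V_\alpha$ and $\fg_\Z\subset\fg$, an arithmetic subgroup $\Gamma$ preserving them, and $K$-invariant Euclidean norms. The group $\Gamma$ has finitely many orbits in $X(\Q)$ \cite[Proposition 15.6]{Borel}.

For $x\in X(\R)$, let $\mathbf x_\alpha$ span the corresponding line of $V_\alpha$. The cocycle $c(g,x)=(\log(\|g\mathbf x_\alpha\|/\|\mathbf x_\alpha\|))_\alpha$ defines an action of $G(\R)$ on $\hat X=X(\R)\times\fa$ by
\[
g(x,z)=(gx,z+c(g,x)).
\]
This action commutes with the translations $(x,z)\mapsto(x,z)+y=(x,z+y)$. The Jacobian of $g$ at $x$ with respect to $\mu_X$ is $e^{-\varrho(c(g,x))}$, so $\hat\mu$ is $G(\R)$-invariant. For $v\in X(\Q)$ put $\hat v=(v,\bh(v))$. Then $g\hat v=(gv,\bh_g(v))$, and $v\mapsto\hat v$ is $\Gamma$-equivariant.

For $Z\in\fu^-$ write $c(Z)=c(e^Z,P)$. We normalize the Lebesgue measure on $\fu^-$ so that $d\mu_X=e^{-\varrho(c(Z))}dZ$ in the charts $p_x$.

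\subsection{Tangent lattices}

We give $T_xX=\fg/\fp_x$ the quotient norm, and we write $\|w\|_g=\|g_*w\|$. For $v\in X(\Q)$, let $\mathcal T_v$ be the image of $\fg_\Z$ in $T_vX$. Its dual lattice is $\fg_\Z^*\cap\fp_v^\perp$, with the norm $\|g\xi\|$. By the Jacobian formula and the finiteness of $\Gamma\backslash X(\Q)$,
\begin{equation}\label{eq:covol}
\operatorname{covol}_g(\mathcal T_v)\asymp e^{-\varrho(\bh_g(v))}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:twisted}(1)]
Let $\psi\in\Lambda_\alpha^*$ be non-zero. Since $V_\alpha$ is irreducible, there is a least $j<\dim V_\alpha$ for which the multilinear form
\[
\Phi(Z_1,\dots,Z_j)=\psi(Z_1\cdots Z_j\mathbf v_\alpha)
\]
on $\fg$ is non-zero. By minimality, $\Phi$ is symmetric and vanishes when $Z_j\in\fp_v$. So it is a form on $T_vX$. Its values on $\mathcal T_v$ are rational with bounded denominators, and
\[
|\Phi(w_1,\dots,w_j)|\lesssim\|g\psi\|\,\|g\mathbf v_\alpha\|\,\|w_1\|_g\cdots\|w_j\|_g.
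\]
If $\slope_g(v)\ge0$, Mahler's transference theorem gives $n$ independent vectors of $\mathcal T_v$ with $\|w\|_g\lesssim1$. The form $\Phi$ is non-zero on some $j$-tuple of them. Hence $\|g\psi\|\,\|g\mathbf v_\alpha\|\gtrsim1$, which is the claim.
\end{proof}

\subsection{Counting and equidistribution}

We need the following result. It is \cite[Theorem 3.3]{HS}, where it is deduced from Shi \cite[Theorem 1.6]{Shi}. Let $P^1\subset P(\R)$ be the common kernel of the $\varpi_\alpha$.

\begin{theorem}[Translates of periodic orbits]\label{th:shi}
For every arithmetic subgroup $\Gamma'$ there are $\delta>0$ and $j\ge1$ such that, for all $\psi\in\mathcal C_c^\infty(G(\R)/\Gamma')$ and $y\in\fa$,
\[
\Big|\int_{P^1/\Gamma'\cap P^1}\psi(e^yl\Gamma')\,dl-\int_{G(\R)/\Gamma'}\psi\Big|\lesssim\|\psi\|_{C^j}\,e^{-\delta\fl y},
\]
the integrals being taken for the invariant probability measures.
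\end{theorem}

The unfolding argument of \cite{MSG,HS} turns this into a count for the untwisted height.

\begin{proposition}\label{pr:global}
There are $\kappa,\delta>0$ such that, for all $y\in\fa$ and $\phi\in\Lip_R$,
\[
e^{-\varrho(y)}\sum_{v\in X(\Q)}\phi(\hat v-y)=\kappa\int\phi\,d\hat\mu+O_R\big(\|\phi\|\min(1,e^{-\delta\fl y})\big).
\]
\end{proposition}

\begin{proof}
Heights are bounded below, so we may assume $\fl y\ge-O_R(1)$. We may also assume $\|\phi\|=1$. It suffices to treat one orbit $\Gamma g_0P$, with $g_0\in G(\Q)$. Put $\Gamma'=g_0^{-1}\Gamma g_0$ and replace $\phi$ by $\phi\circ g_0$. The sum becomes a constant multiple of $E_\phi(\Gamma')$, where
\[
E_\phi(g\Gamma')=\sum_{\gamma\in\Gamma'/\Gamma'\cap P^1}\phi(g\gamma\hat x_0-y)
\]
and $\hat x_0$ is a fixed point of $\hat X$ above $P$. Let $\psi\ge0$ be a smooth function of integral one, supported within $\eta$ of the identity coset, with $\|\psi\|_{C^j}\lesssim\eta^{-C}$. Unfolding shows that $\int E_\phi\psi$ is a constant multiple of
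\[
\int_K\int_\fa\phi(ke^z\hat x_0-y)\Big(\int_{P^1/\Gamma'\cap P^1}\psi(ke^zl\Gamma')\,dl\Big)e^{\varrho(z)}\,dz\,dk.
\]
Here $z=y+O_R(1)$, so the inner integral is $1+O_R(\eta^{-C}e^{-\delta\fl y})$. The same applies to $\phi^\pm=\phi\pm C\eta\mathbf 1_{|z|\le R+C}$. We have $\phi^-(g\hat x)\le\phi(\hat x)\le\phi^+(g\hat x)$ for $g$ within $\eta$ of the identity, and therefore
\[
\int E_{\phi^-}\psi\le E_\phi(\Gamma')\le\int E_{\phi^+}\psi.
\]
Take $\eta\asymp e^{-c\fl y}$ with $c$ small.
\end{proof}

\section{Counting free points for twisted heights}

\subsection{Reduction theory and Schubert cells}\label{ss:cells}

Let $B$ be a minimal parabolic $\Q$-subgroup, $N$ its unipotent radical, and $T\subset B$ a maximal $\Q$-split torus. Put
\[
A_B=\{a\in T(\R)^\circ\ :\ \beta(a)\le1\text{ for all roots }\beta\text{ of }N\}.
\]
The operators $\Ad(a)$, $a\in A_B$, are uniformly bounded on $\fb=\operatorname{Lie}B$. By reduction theory \cite[Théorème 15.5]{Borel}, there are finitely many pairs $(B,T)$ such that every $g\in G(\R)$ can be written, for one of them, as
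\begin{equation}\label{eq:siegel}
g=g_1a\gamma,\qquad g_1\text{ in a fixed compact set},\quad a\in A_B,\quad\gamma\in\Gamma.
\end{equation}
Until \S\ref{ss:end} we fix an arbitrary pair $(B,T)$.

By the Bruhat decomposition \cite[\S5]{BT}, $X(\Q)$ is covered by finitely many \emph{cells}. Each is the $N$-orbit of a rational point fixed by the centralizer of $T$, and a $\Q$-subgroup of $N$ acts simply transitively on it. Exactly one cell is open. We write it $X_B=Uo$, where $U\subset N$ acts simply transitively and $o$ is the fixed point. If $\varphi_\alpha\in\Lambda_\alpha^*$ is a primitive $B$-eigenvector, then
\[
X_B=\{x\ :\ \varphi_\alpha(\mathbf x_\alpha)\neq0\text{ for all }\alpha\in I\}.
\]
On $\hat X_B=X_B(\R)\times\fa$ define
\[
\bq(x,z)_\alpha=z_\alpha+\log\frac{|\varphi_\alpha(\mathbf x_\alpha)|}{\|\mathbf x_\alpha\|}.
\]
This function is $N(\R)$-invariant. For rational $v$ we write $\bq(v)=\bq(\hat v)$. Then $\bq(v)_\alpha=\log|\varphi_\alpha(\mathbf v_\alpha)|\ge0$, so $\bq(v)$ records the denominators of $v$.

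We use $(u,\bq)\in U(\R)\times\fa$ as coordinates on $\hat X_B$. By invariance, $d\hat\mu=du\,e^{\varrho(\bq)}d\bq$ for a Haar measure $du$.

For $a\in A_B$, define $\sigma_a\in\fa$ by $a\varphi_\alpha=e^{-(\sigma_a)_\alpha}\varphi_\alpha$. Then
\begin{equation}\label{eq:aaction}
a(u,\bq)=(aua^{-1},\bq+\sigma_a),\qquad 0\le\sigma_a\le\sigma(a)+O(1),\qquad|\log a|\lesssim|\sigma_a|.
\end{equation}
For the first and last inequalities, note that the weight of $\varphi_\alpha$ is a combination, with positive coefficients, of all the simple roots of one $\Q$-simple factor, and that every factor occurs.

We shall use the following fact twice; see \cite[Corollary 5.7]{YC}.

\smallskip
\noindent(V) \emph{In a semialgebraic family of subsets of $X(\R)$ of dimension at most $m$, every member is covered by $O(\varepsilon^{-m})$ balls of radius $\varepsilon\le1$. In particular, the $m$-dimensional volumes of the members are bounded.}

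\subsection{The big cell}

Let $\Delta=\Gamma\cap U$, a cocompact lattice in $U(\R)$. Fix a bounded open neighborhood $\Omega$ of the identity in $U(\R)$ such that the sets $\Omega\gamma$, $\gamma\in\Delta$, are disjoint. For $E\subset\hat X_B$ put
\[
E^+=\{u\hat x+z\ :\ u\in\Omega,\ \hat x\in E,\ |z|<1\}.
\]

\begin{lemma}\label{lm:upper}
The number of $\Delta$-orbits in $X_B(\Q)$ with $|\bq-y|<1$ is $O(e^{\varrho(y)})$. For every $E\subset\hat X_B$,
\[
\#\{v\in X_B(\Q):\hat v\in E\}\lesssim\hat\mu(E^+).
\]
\end{lemma}

\begin{proof}
Every orbit meets a fixed compact subset of $X_B(\R)$, on which $\bh=\bq+O(1)$. So the first claim follows from Proposition~\ref{pr:global}.

Consider one orbit, on which $\bq$ takes the value $\bq_0$, and let $|y-\bq_0|<1$. The sets $\Omega v$, for $v$ in the orbit with $\hat v\in E$, are disjoint and have the same volume. They lie in the slice $E^+_y=\{u:(u,y)\in E^+\}$. So their number is $\lesssim\int_{|y-\bq_0|<1}\operatorname{vol}(E_y^+)\,dy$. Summing over the orbits gives the bound $\int\operatorname{vol}(E^+_y)e^{\varrho(y)}dy=\hat\mu(E^+)$.
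\end{proof}

\begin{proposition}\label{pr:big}
Let $a\in A_B$, $y\in\fa$ and $\ell=\fl{y-\sigma_a}$. For $\phi\in\Lip_R$,
\[
e^{-\varrho(y)}\sum_{v\in X_B(\Q)}\phi(a\hat v-y)=\kappa\int\phi\,d\hat\mu+O_R\big(\|\phi\|\min(1,e^{-\delta\ell})\big).
\]
\end{proposition}

\begin{proof}
Assume $\|\phi\|=1$, and allow constants to depend on $R$. For $D\in\R$ let $E_D=\{|z|\le R,\ \fl\bq\le-D\}\subset\hat X_B$. The sets $a\Omega a^{-1}$ stay in a bounded subset of $U(\R)$, whose elements preserve $\bq$ and move $z$ by $O(1)$. Lemma~\ref{lm:upper}, applied to $a^{-1}(E_D+y)$, gives
\begin{equation}\label{eq:boundary}
\begin{aligned}
e^{-\varrho(y)}\#\{v:a\hat v-y\in E_D\}&\lesssim\hat\mu\{|z|\le R+C,\ \fl\bq\le1-D\}\\
&\lesssim\min(1,e^{-cD}).
\end{aligned}
\end{equation}
The last step is the usual sublevel set estimate for the analytic functions $\varphi_\alpha(\mathbf x_\alpha)^2/\|\mathbf x_\alpha\|^2$. Letting $D\to-\infty$ proves the proposition for $\ell\le0$.

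Let now $\ell>0$ and $D\ge1$. Multiply $\phi$ by a Lipschitz function of $\fl\bq$ that equals $1$ on $[-D,+\infty)$ and $0$ on $(-\infty,-D-1]$, and call the product $\phi'$. By \eqref{eq:boundary}, replacing $\phi$ by $\phi'$ changes both sides by $O(e^{-cD})$.

The coordinates of $u$ are regular functions on $X_B$, so they are quotients of sections by powers of $\prod\varphi_\alpha$. They are therefore $O(e^{CD})$ on the support of $\phi'$. Writing $uu'=(uu'u^{-1})u$, we see that $\phi'$ is $O(e^{CD})$-Lipschitz for a left-invariant metric on $U(\R)\times\fa$. Moreover, a bounded neighborhood of its support has measure $O(e^{CD})$.

Put $\Phi(\hat x)=\phi'(a\hat x-y)$. Conjugation by $a$ is uniformly Lipschitz for the left-invariant metric. By \eqref{eq:aaction}, the function $\Phi$ is $O(e^{CD})$-Lipschitz and is supported in $\{\fl\bq\ge\ell-D-1\}$. A bounded neighborhood of its support has measure $O(e^{\varrho(y)+CD})$.

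Choose a smooth compactly supported $\theta\ge0$ on $U(\R)\times\fa$ whose left translates under $\Delta\times\Z^I$ have sum $1$. Put $\Phi_{\gamma,j}(\hat x)=\theta(\hat x)\Phi(\gamma\hat x+j)$. Since $X_B(\Q)$ is $\Delta$-invariant,
\[
\sum_v\Phi(\hat v)=\sum_{(\gamma,j)\in\Delta\times\Z^I}\ \sum_v\Phi_{\gamma,j}(\hat v-j).
\]
The functions $\Phi_{\gamma,j}$ are supported in a fixed compact subset of $\hat X_B$ and have norm $O(e^{CD})$. Those that are non-zero have $\fl j\ge\ell-D-O(1)$, and the sum of $e^{\varrho(j)}$ over them is $O(e^{\varrho(y)+CD})$. Applying Proposition~\ref{pr:global} to each, we obtain
\[
e^{-\varrho(y)}\sum_v\Phi(\hat v)=\kappa\int\phi'\,d\hat\mu+O(e^{CD-\delta\ell}).
\]
Take $D=1+c\ell$ with $c$ small.
\end{proof}

\subsection{Most points of the big cell are free}

\begin{proposition}\label{pr:nonfree}
With the same notation, for $M\ge0$,
\[
\#\{v\in X_B(\Q):|\bh_a(v)-y|\le R,\ \slope_a(v)<M\}\lesssim_Re^{\varrho(y)}\min(1,e^{CM-\delta\ell}).
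\]
\end{proposition}

\begin{proof}
The bound $O(e^{\varrho(y)})$ follows from Proposition~\ref{pr:big}, so assume $\ell>0$. Let $v=uo$ be counted, and let $\xi\in\fg_\Z^*\cap\fp_v^\perp$ be non-zero with $\|a\xi\|<e^M$. Since $v$ lies in the open orbit, $\fb+\fp_v=\fg$. So the restriction $\bar\xi$ of $\xi$ to $\fb$ is non-zero. As $\Ad(a)$ is bounded on $\fb$, we have $\|\bar\xi\|\lesssim e^M$. This leaves $O(e^{CM})$ possibilities for $\bar\xi$.

Fix one of them, and put $\mathfrak s=\fb\cap\fp_o$. The point $v$ lies in
\[
\Sigma=\{uo\ :\ \bar\xi(\Ad(u)\mathfrak s)=0\}.
\]
The span of the spaces $\Ad(u)\mathfrak s$, $u\in U$, is stable under $B=U\operatorname{Stab}_B(o)$. It contains the centralizer of $\operatorname{Lie}T$, hence also $[\operatorname{Lie}T,\operatorname{Lie}N]=\operatorname{Lie}N$. So it equals $\fb$. It follows that $\Sigma$, and therefore $a\Sigma$, lies in the zero set of a non-zero polynomial in $u$ of bounded degree.

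By (V), the indicator function of $a\Sigma\times\{|z|\le R\}$ is majorized by a non-negative function in $\Lip_{R+1}$ with integral $O_R(\varepsilon)$ and norm $O(1/\varepsilon)$. By Proposition~\ref{pr:big}, the set $\Sigma$ contributes $O_R(e^{\varrho(y)}(\varepsilon+\varepsilon^{-1}e^{-\delta\ell}))$ points. Take $\varepsilon=e^{-\delta\ell/2}$.
\end{proof}

\subsection{Few points of the small cells are free}

Let $W$ be a cell of dimension $m<n$. For $v\in W(\Q)$ put
\[
J_a(v)=\operatorname{covol}_a(\mathcal T_v\cap T_vW).
\]
The next lemma is the key estimate. Comparing a sum with an adelic integral is familiar from \cite{CLT}, and the bound on $p$-adic volumes is in the spirit of \cite{Oesterle}.

\begin{lemma}\label{lm:adelic}
Uniformly for $a\in A_B$ and $D\ge2$,
\[
\sum_{v\in W(\Q),\ |\bh(v)|\le D}J_a(v)\lesssim D^C.
\]
\end{lemma}

\begin{proof}
If $m=0$ the sum is at most $1$, so let $m\ge1$. Let $U'\subset N$ act simply transitively on $W$, and let $Z_1,\dots,Z_m\in\fg_\Z$ be a basis of its Lie algebra. These vector fields define a $U'$-invariant section $\zeta=Z_1\wedge\dots\wedge Z_m$ of $\wedge^mTW$. Its dual volume form defines invariant measures $dw$ on $W(\R)$ and on each $W(\Q_p)$. Let $\|\cdot\|_p$ be the norm given by the image of $\fg_\Z\otimes\Z_p$ in the tangent spaces. By the product formula,
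\[
J_a(v)=\|\zeta(v)\|_a\prod_p\|\zeta(v)\|_p.
\]

Embed $X$ in the projective space of $\bigotimes\Lambda_\alpha$, and put $\partial W=\overline W\setminus W$. Choose a finite set of primes $S$ such that, over $\Z[1/S]$, the following hold: $X$ is smooth, its tangent bundle is generated by $\fg_\Z$, the $Z_i$ form a basis of $\operatorname{Lie}U'$, and the orbit map is an isomorphism $U'\simeq\overline W\setminus\partial W$.

Let $\rad(v)$ be the product of the primes $p\notin S$ with $v\notin W(\Z_p)$. Each of these primes divides the values at $v$ of the integral forms that define $\partial W$, and one of these values is non-zero. Hence $\log\rad(v)\lesssim1+|\bh(v)|$. With $\eta=1/D$, it therefore suffices to prove that
\begin{equation}\label{eq:dirichlet}
\sum_{v\in W(\Q)}J_a(v)\rad(v)^{-\eta}\lesssim\eta^{-C}.
\end{equation}

Put $f_p(w)=p^{-\eta}\|\zeta(w)\|_p$ if $p\notin S$ and $w\notin W(\Z_p)$, and $f_p(w)=\|\zeta(w)\|_p$ otherwise. The product $\prod f_p$ is invariant under a compact open subgroup $K'$ of the finite adelic points of $U'$. Let $\Omega'$ be a small neighborhood of the identity in $U'(\R)$. Since $a\Omega'a^{-1}$ is uniformly bounded, $\|\zeta(uw)\|_a\asymp\|\zeta(w)\|_a$ for $u\in\Omega'$. The adelic sets $(\Omega'\times K')v$, for $v\in W(\Q)$, are disjoint and have the same volume. So the sum in \eqref{eq:dirichlet} is
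\[
\lesssim\int_{W(\R)}\|\zeta\|_a\,dw\ \prod_p\int_{W(\Q_p)}f_p\,dw.
\]
The real integral is the $m$-dimensional Riemannian volume of $aW(\R)$. It is bounded, by (V).

For the $p$-adic integrals, cover the projective space by the standard charts in which the affine coordinates $z_i$ lie in $\Z_p$. In such a chart, $\|\zeta\|_p\lesssim\max_{\mathbf i}|dz_{\mathbf i}(\zeta)|_p$, where $z_{\mathbf i}$ runs over the projections to $m$ coordinates. Indeed, there is equality for $p\notin S$, and for $p\in S$ the bound follows by compactness. By Bézout's theorem, a fiber of $z_{\mathbf i}$ contains at most $\deg\overline W$ points at which $dz_{\mathbf i}(\zeta)\neq0$. The change of variables formula then gives, for any Borel subset $E$ of $W(\Q_p)$ in the chart,
\[
\int_E\|\zeta\|_p\,dw\lesssim\sum_{\mathbf i}\operatorname{vol}z_{\mathbf i}(E).
\]
In particular all the local integrals are finite.

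Let $p\notin S$. Points outside $W(\Z_p)$ reduce to $\partial W(\mathbb F_p)$, which has $O(p^{m-1})$ elements. So their projections have volume $O(1/p)$. On $W(\Z_p)$, which has volume $1$, we have $f_p\le1$. Thus $\int f_p\,dw\le1+Cp^{-1-\eta}$, and the Euler product is $O(\eta^{-C})$.
\end{proof}

\begin{proposition}\label{pr:small}
For $a\in A_B$, $y\in\fa$ and $M\ge-R$,
\[
\#\{v\in W(\Q):|\bh_a(v)-y|\le R,\ \slope_a(v)\ge M\}\lesssim_R(1+|y|+|\log a|)^C\,e^{\varrho(y)-M}.
\]
\end{proposition}

\begin{proof}
Let $v$ be counted. The covectors in $\mathcal T_v^*$ that vanish on $T_vW$ form a lattice of rank $n-m\ge1$. It is dual to $\mathcal T_v/(\mathcal T_v\cap T_vW)$, so its covolume is $J_a(v)/\operatorname{covol}_a(\mathcal T_v)$. Its non-zero vectors have norm at least $e^M$. By Minkowski's theorem, its covolume is $\gtrsim_Re^M$. Together with \eqref{eq:covol}, this gives $J_a(v)\gtrsim_Re^{M-\varrho(y)}$. Since $|\bh(v)|\lesssim_R1+|y|+|\log a|$, the result follows from Lemma~\ref{lm:adelic}.
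\end{proof}

\subsection{The uniform formula}\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{th:twisted}(2)]
If $\fl{y-\sigma(g)}<-C-R$, the sum is empty by (1), and $\mathcal E\ge1$. So assume $\sigma(g)\le y+O_R(1)$.

Write $g=g_1a\gamma$ as in \eqref{eq:siegel}. By $\Gamma$-invariance we may take $\gamma=1$. The function $\phi\circ g_1$ lies in $\Lip_{R+O(1)}$, has the same integral as $\phi$, and has comparable norm. Moreover $\sigma(g)=\sigma(a)+O(1)$ and $\slope_g=\slope_a+O(1)$. By \eqref{eq:aaction},
\[
\fl{y-\sigma_a}\ge\fl{y-\sigma(g)}-O(1),\qquad|\log a|\lesssim_R1+|y|.
\]
The sum to be estimated is the sum over $X_B(\Q)$, minus the terms of $X_B(\Q)$ with $\slope_g<M$, plus the terms of the other cells with $\slope_g\ge M$. These three quantities are estimated by Propositions~\ref{pr:big}, \ref{pr:nonfree} and~\ref{pr:small}.
\end{proof}

\section{Asymptotic behavior of free zooming measures}

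\subsection{Zooming with all heights controlled}

\begin{proposition}\label{pr:zoom}
Let $f$ be a Lipschitz function with compact support on $\fu^-\times\fa$. For $x\in X(\R)$, $s\ge0$, $y\in\fa$ and $M\ge C_f$,
\[
\sum_{\substack{v\in X(\Q)\cap\,\mathcal U_x\\ \slope(v,s)\ge M}}f\big(a_s\cdot p_x(v),\bh(v)-y\big)=e^{\varrho(y-sY)}\Big(\kappa\int f\,dZ\,e^{\varrho(z)}dz+O_f(\mathcal E')\Big),
\]
where
\[
\mathcal E'=e^{-s}+\min\big(1,e^{CM-\delta\fl{y-S_x(s)}}\big)+(1+|y|+s)^Ce^{-M}.
\]
The sum vanishes unless $\fl{y-S_x(s)}\ge-C_f$. The constants depend on $f$ only through its norm and a bound for its support.
\end{proposition}

\begin{proof}
We may assume $f\ge0$. Put $g=a_sk_x^{-1}$. If $Z=a_s\cdot p_x(v)$, then
\begin{equation}\label{eq:change}
gv=e^ZP,\qquad\bh_g(v)=\bh(v)-sY+c(Z)-c(a_{-s}\cdot Z).
\end{equation}
The summand is therefore $\phi(gv,\bh_g(v)-(y-sY))$, where
\[
\phi(e^ZP,z)=f\big(Z,z-c(Z)+c(a_{-s}\cdot Z)\big).
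\]
The norm and the support of $\phi$ are bounded uniformly in $s$, and $\int\phi\,d\hat\mu=\int f\,dZ\,e^{\varrho(z)}dz+O_f(e^{-s})$.

For bounded $Z$, write $k_x^{-1}k_v=e^{a_{-s}\cdot Z}p$ with $p\in P(\R)$ bounded. Then $g=e^Z(a_spa_s^{-1})a_sk_v^{-1}$, and $a_spa_s^{-1}$ is bounded. Hence $\slope(v,s)=\slope_g(v)+O_f(1)$. Apply Theorem~\ref{th:twisted} with the thresholds $M\pm O_f(1)$.
\end{proof}

Let $\mathbf s(x)\in\fa$ be the coordinatewise upper limit of $S_x(s)/s$. Taking $s=\tau t$, $y=tu$ and $M=\sqrt t$, and approximating by Lipschitz functions, we obtain the following.

\begin{corollary}
Let $x\in X(\R)$, $u\in\fa$ and $\tau>0$. Let $\mathcal D\subset\fa$ be bounded with negligible boundary, and let $f\in\mathcal C_c(T_xX)$. If $\fl{u-\tau\mathbf s(x)}>0$, then
\[
e^{-t\varrho(u-\tau Y)}\sum_{\substack{\bh(v)\in tu+\mathcal D\\ \slope(v,\tau t)\ge\sqrt t}}f(a_{\tau t}\cdot p_x(v))\longrightarrow\kappa\int_{\mathcal D}e^{\varrho(z)}dz\int f\,dZ.
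\]
If $\fl{u-\tau\mathbf s(x)}<0$, the sum vanishes for arbitrarily large $t$.
\end{corollary}

At the points with zero rate of escape, which are those treated in \cite{HS}, one has $\mathbf s(x)=Y$.

\subsection{The anticanonical height}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Minkowski's theorem gives $\sigma(g)\ge-O(1)$. The norm of $a_s^{-1}$ on $V_\alpha^*$ is $O(e^{sY_\alpha^*})$. Hence, uniformly in $x$,
\begin{equation}\label{eq:Sbounds}
sY-O(1)\le S_x(s)\le s(Y+Y^*)+O(1).
\end{equation}
This proves the inequalities in (3).

For (1), put $S=S_x(\tau t)$ and $t'=t-\varrho(S)$. Then $t'\asymp t$ for large $t$, and by \eqref{eq:Sbounds} this is uniform in $x$ when $\tau<\tau_X$. The estimates below depend on $x$ only through this comparison.

Let $\psi\ge0$ be a Lipschitz function on $\R$, equal to $1$ near $-\infty$ and to $0$ near $+\infty$. For any $w=o(t)$ in $\fa$, integration over the level sets of $\varrho$ gives
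\begin{equation}\label{eq:cone}
\int_{y\ge S+w}\psi(\varrho(y)-t)e^{\varrho(y)}dy\sim\frac{e^t\,t'^{\,r-1}}{(r-1)!\prod n_\alpha}\int_\R\psi(u)e^udu.
\end{equation}
We may assume that $f$ is Lipschitz and non-negative. First replace the condition $H(v)\le e^t$ by the weight $\psi(\varrho(\bh(v))-t)$. Let $\theta\ge0$ be a smooth compactly supported function on $\fa$ with integral $1$. The weighted sum is the integral over $y\in\fa$ of the sums in Proposition~\ref{pr:zoom}, with $s=\tau t$, $M=\sqrt t$, and the test functions
\[
(Z,z)\mapsto f(Z)\,\theta(z)\,\psi(\varrho(y+z)-t).
\]
Only those $y$ with $\fl{y-S}\ge-O(1)$ and $\varrho(y)\le t+O(1)$ contribute. For them $|y|\lesssim t$, so $\mathcal E'=O(1)$. If moreover $\fl{y-S}\ge t^{2/3}$, then $\mathcal E'=o(1)$. Since the right-hand side of \eqref{eq:cone} does not depend on $w$, the remaining $y$ make a negligible contribution. Letting $\psi$ approach $\mathbf 1_{(-\infty,0]}$ from above and from below, we obtain (1) with
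\[
c_X=\frac{\kappa}{(r-1)!\prod n_\alpha}.
\]
The same summation applied to Proposition~\ref{pr:global} shows that this is the constant of the global count.

For (2), choose $t_j\to+\infty$ with $\varrho(S_x(\tau t_j))-t_j\to+\infty$. By the vanishing statement in Proposition~\ref{pr:zoom}, a free point whose rescaled position lies in a given compact set satisfies $\varrho(\bh(v))\ge\varrho(S_x(\tau t_j))-O(1)$. For large $j$ this exceeds $t_j$.

Finally let $x=g_0P$ with $g_0\in G(\Q)$, and write $g_0=k_xp$ with $p\in P(\R)$. Choose a non-zero $\psi_\alpha\in\Lambda_\alpha^*$ such that $g_0^{-1}\psi_\alpha$ is an eigenvector of $Y$ with eigenvalue $Y_\alpha^*$. Since $a_spa_s^{-1}$ is bounded,
\[
\|a_sk_x^{-1}\psi_\alpha\|\lesssim e^{-sY^*_\alpha}.
\]
So the upper bound in \eqref{eq:Sbounds} is attained up to $O(1)$, and $\tau(x)=\tau_X$.

Suppose that $\|a_s\cdot p_x(v)\|\le1$ and that all the integers $\psi_\alpha(\mathbf v_\alpha)$ are non-zero. Then \eqref{eq:change} gives $\bh(v)\ge s(Y+Y^*)-O(1)$. Thus $\beta_{\rm ess}(x)\le\tau_X$.

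Conversely, let $\beta<\tau<\tau_X$. Suppose that the points with $\operatorname{d}(x,v)\le H(v)^{-\beta}$ satisfy a non-trivial polynomial equation in the chart $p_x$. Then the limit of the normalized measures $\mu^{\rm free}_{x,\tau,t}$ is carried by the zero set of the part of lowest weight of that polynomial. This contradicts (1).
\end{proof}

\section{The critical zoom at a rational point}

In this section $x$ is rational and $B$ fixes $x$. We keep the notation of \S\ref{ss:cells}, and we put $\iota(Z)=k_xe^ZP$, $\varepsilon=e^{-\tau t}$ and $\nu=\varrho(\bd)-n$.

\subsection{The tangent cones of the Schubert divisors}\label{ss:tangent}

Let $e_\alpha$ be a unit vector in the $P$-stable line of $V_\alpha$. We define $F_\alpha$ as the homogeneous part of lowest degree of the polynomial $Z\mapsto\varphi_\alpha(k_xe^Ze_\alpha)$. Its degree is $d_\alpha$. We have $d_\alpha\ge1$, because $\varphi_\alpha$ and $\mathbf x_\alpha$ are $B$-eigenvectors with non-zero dominant weights, so that $\varphi_\alpha(\mathbf x_\alpha)=0$. Put
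\[
\mathcal O=\{Z\in T_xX:F_\alpha(Z)\neq0\text{ for all }\alpha\},\qquad d\omega=\frac{dZ}{F^\varrho(Z)}.
\]
For $w=\iota(\varepsilon Z)$, set $F_{\alpha,\varepsilon}(Z)=\varepsilon^{-d_\alpha}|\varphi_\alpha(\mathbf w_\alpha)|/\|\mathbf w_\alpha\|$. As $\varepsilon\to0$, this function tends to $|F_\alpha|$ locally uniformly.

Comparing the two expressions of $\hat\mu$, we find that the Haar measure on $X_B(\R)$ reads
\begin{equation}\label{eq:haar}
du=\varepsilon^{-\nu}(1+o(1))\,d\omega(Z),
\end{equation}
locally uniformly on $\mathcal O$. For $v=\iota(\varepsilon Z)\in X_B(\Q)$, the definition of $\bq$ gives
\begin{equation}\label{eq:condition}
H_\chi(v)\le e^t\iff e^{\chi(\bq(v))}\le Q\prod_\alpha F_{\alpha,\varepsilon}(Z)^{\chi_\alpha},\qquad Q=e^{t(1-\tau\chi(\bd))}.
\end{equation}
The group $U(\R)$ fixes $x$, so it acts linearly on $T_xX$, and $\varepsilon^{-1}p_x(u\iota(\varepsilon Z))\to uZ$ locally uniformly. This action preserves each $|F_\alpha|$ and the measure $\omega$.

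Write $\iota(Z)=u(Z)o$ when $\iota(Z)\in X_B$. The coordinates of $u(\varepsilon Z)$ are Laurent series in $\varepsilon$, with coefficients in the ring $\mathcal A=\R[Z][1/\prod F_\alpha]$. Every element of $U(\mathcal A(\!(\varepsilon)\!))$ is uniquely the product of an element of $U(\mathcal A[\![\varepsilon]\!])$ and an element of $U(\mathcal A[\varepsilon^{-1}])$ with constant term $1$. This is clear for a vector group, and it follows in general by induction on a central series. We obtain
\begin{equation}\label{eq:birkhoff}
u(\varepsilon Z)=b(Z,\varepsilon)\,P_Z(1/\varepsilon),
\end{equation}
where $P_Z$ is a polynomial curve in $U(\R)$ with $P_Z(0)=1$. The rational function $b(Z,\varepsilon)$ is regular along $\mathcal O\times\{0\}$; put $b(Z)=b(Z,0)$. By uniqueness, for $\lambda>0$,
\begin{equation}\label{eq:homog}
b(\lambda Z)=b(Z),\qquad P_{\lambda Z}(s)=P_Z(s/\lambda).
\end{equation}

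The \emph{hull} of a subset of $U(\R)$ is the smallest $\Q$-subgroup containing it. Let $L$ be the hull of the union of the curves $P_Z$. For each of the countably many proper $\Q$-subgroups of $L$, the $Z$ for which it contains $P_Z$ form a proper algebraic subset of $\mathcal O$. So $L$ is the hull of $P_Z$ for almost every $Z$. Define
\[
\pi\colon X_B\to U/L,\quad uo\mapsto uL,\qquad\pi_0\colon\mathcal O\to(U/L)(\R),\quad Z\mapsto b(Z)L.
\]
By \eqref{eq:birkhoff}, $\pi(\iota(\varepsilon Z))\to\pi_0(Z)$ locally uniformly. Hence $\pi_0$ is $U(\R)$-equivariant, and therefore a surjective submersion. By \eqref{eq:homog}, its fibers are cones.

Fix an invariant measure on $(U/L)(\R)$, and disintegrate $\omega$ and $du$ over it. For each $\eta\in(U/L)(\R)$, this gives a smooth positive measure $\omega_\eta$ on the cone $\pi_0^{-1}(\eta)$, with $u_*\omega_\eta=\omega_{u\eta}$, and an invariant measure on $\pi^{-1}(\eta)$. For rational $\eta$, let $\Delta_\eta$ be its stabilizer in $\Delta$, and let $V_\eta$ be the volume of the compact space $\Delta_\eta\backslash\pi^{-1}(\eta)(\R)$. Put
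\[
\vartheta_\eta(q)=\frac1{V_\eta}\,\#\big(\Delta_\eta\backslash\{v\in\pi^{-1}(\eta)(\Q):e^{\chi(\bq(v))}\le q\}\big).
\]
This is the density, in the fiber, of the rational points of denominator at most $q$. The limit measure in Theorem~\ref{th:critical} is
\begin{equation}\label{eq:limit}
\lambda_x=\sum_{\eta\in(U/L)(\Q)}\vartheta_\eta(F^\chi)\,\omega_\eta.
\end{equation}

\subsection{Zooming on a single orbit}

\begin{lemma}\label{lm:nil}
Let $L'\subset U$ be a $\Q$-subgroup. Let $P_j$ be polynomial curves of bounded degree in $L'(\R)$, converging to a curve $P_\infty$ with $P_\infty(0)=1$ and hull $L'$. If $T_j\to+\infty$, then the measures $T_j^{-1}\int_0^{T_j}\delta_{P_j(s)\Delta}\,ds$ converge to the invariant probability measure on $L'(\R)\Delta/\Delta$.
\end{lemma}

\begin{proof}
A horizontal character is a non-zero homomorphism $\xi\colon L'(\R)\to\R$ that is integral on $\Delta\cap L'$. We use the theorem of Green and Tao \cite[Theorem 2.9]{GT}. If a polynomial sequence $(P(i)\Delta)_{i\le N}$ of bounded degree fails to be equidistributed with a fixed precision, then there is a horizontal character $\xi$, in a fixed finite set, with the following property: for every $k\ge1$, the coefficient of $\binom ik$ in $\xi(P(i))$ is within $O(N^{-k})$ of an integer.

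By assumption, no $\xi\circ P_\infty$ is constant. Choose $h>0$ such that the leading coefficient of $s\mapsto\xi(P_\infty(hs))$ is irrational for every $\xi$. Let $k$ be the degree of this polynomial, and let $s_j\in[0,h]$ be arbitrary. The coefficient of $\binom ik$ in $\xi(P_j(s_j+hi))$ tends to an irrational number. So the sequences $(P_j(s_j+hi)\Delta)_{i\le T_j/h}$ equidistribute. Integrate over $s_j$.
\end{proof}

For $w=u_wo\in X_B(\R)$, consider the measure on $\mathcal O$
\[
\Theta_\varepsilon(w)=\varepsilon^\nu\sum_{\gamma\in\Delta}\delta_{\varepsilon^{-1}p_x(\gamma w)},
\]
where terms that are undefined or lie outside $\mathcal O$ are omitted.

\begin{proposition}\label{pr:orbit}
As $\varepsilon\to0$, the measures $\Theta_\varepsilon(w)$ are bounded on compact subsets of $\mathcal O$, uniformly in $w$.
\begin{enumerate}
\item If $w$ is rational, then $\Theta_\varepsilon(w)\to V_{\pi(w)}^{-1}\sum_{\eta\in\Delta\pi(w)}\omega_\eta$ vaguely.
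\item For almost every $w\in X_B(\R)$ there is a measure $\Theta(w)$ such that $\Theta_{\varepsilon_j}(w_j)\to\Theta(w)$ whenever $\varepsilon_j\to0$ and $w_j\to w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f\in\mathcal C_c(\mathcal O)$, and let $\psi\in\mathcal C_c(U(\R))$ be non-negative with integral $1$. Put
\[
f_\varepsilon(\iota(\varepsilon Z))=f(Z),\qquad f^\psi(Z)=\int\psi(u)f(uZ)\,du,\qquad\Psi(u\Delta)=\sum_{\gamma\in\Delta}\psi(u\gamma).
\]
Unfolding gives
\[
\sum_{\gamma\in\Delta}\int\psi(u)f_\varepsilon(u\gamma w)\,du=\int_{U(\R)}f_\varepsilon(uw)\Psi(u\Delta)\,du.
\]
By \eqref{eq:haar}, the right-hand side is $O(\varepsilon^{-\nu})$. Taking $f\ge0$ equal to $1$ on a large compact set proves the boundedness. The functions $Z\mapsto\int\psi(u)f_\varepsilon(u\iota(\varepsilon Z))\,du$ tend uniformly to $f^\psi$, with supports in a fixed compact subset of $\mathcal O$. Put $P_{Z,w}=u_wP_Zu_w^{-1}$. Using \eqref{eq:haar} and \eqref{eq:birkhoff}, we find, uniformly in $w$,
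\[
\Theta_\varepsilon(w)(f^\psi)=\int f(Z)\,\Psi\big(b(Z)u_w^{-1}P_{Z,w}(1/\varepsilon)\Delta\big)\,d\omega(Z)+o(1).
\]

Let $\varepsilon_j\to0$ and $w_j\to w$. Suppose that a $\Q$-subgroup $L'$ contains all the curves $P_{Z,w_j}$, and that it is the hull of $P_{Z,w}$ for almost every $Z$. Integrate in polar coordinates. By \eqref{eq:homog}, the integral along a ray is an average over $s\asymp1/\varepsilon_j$ along a single curve $P_{Z,w_j}(s)$, with a weight that is a fixed continuous function of $\varepsilon_js$. Lemma~\ref{lm:nil} and dominated convergence give
\begin{equation}\label{eq:theta}
\Theta_{\varepsilon_j}(w_j)(f^\psi)\to\int f(Z)\int_{L'(\R)/\Delta\cap L'}\Psi(b(Z)u_w^{-1}l\Delta)\,dl\,d\omega(Z),
\end{equation}
where $dl$ is the invariant probability measure. When the support of $\psi$ shrinks, $f^\psi\to f$ uniformly. So the measures $\Theta_{\varepsilon_j}(w_j)$ converge, and their limit is determined by \eqref{eq:theta}.

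For (2), let $L'$ be the hull of the union of all the curves $P_{Z,w}$. As for $L$, it is the hull of $P_{Z,w}$ for almost every pair $(Z,w)$. Conclude by Fubini's theorem.

For (1), take $w_j=w$ and $L'=u_wLu_w^{-1}$, which is the stabilizer of $\eta_0=\pi(w)$. The proposed limit, evaluated at $f^\psi$, equals
\[
\frac1{V_{\eta_0}}\sum_{\gamma\in\Delta/\Delta_{\eta_0}}\int\psi(u\gamma^{-1})\,\omega_{u\eta_0}(f)\,du.
\]
Integrate first along the cosets $uL'(\R)$. The result is the integral over $\eta=u\eta_0$ of $\omega_\eta(f)\int\Psi(ul\Delta)\,dl$. Since $\pi_0(Z)=b(Z)u_w^{-1}\eta_0$, this is the right-hand side of \eqref{eq:theta}.
\end{proof}

\subsection{Convergence of the zooming measures}

\begin{proof}[Proof of Theorem~\ref{th:critical}]
\emph{The critical zoom.} For $\tau=\tau_c$ we have $Q=1$ in \eqref{eq:condition}. Let $Z$ range over a compact subset of $T_xX$. Since $\bq(v)\ge0$ and the functions $F_{\alpha,\varepsilon}(Z)$ are bounded above, \eqref{eq:condition} forces $\bq(v)$ to be bounded. For small $\varepsilon$, it also forces $Z$ to stay in a compact subset of $\mathcal O$. By Lemma~\ref{lm:upper}, a fixed finite set of $\Delta$-orbits contains all the points that contribute.

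The level sets of $F^\chi$ are $\omega_\eta$-negligible, because $F^\chi$ is homogeneous of positive degree and $\omega_\eta$ is a smooth measure on a cone. By Proposition~\ref{pr:orbit}(1),
\[
\varepsilon^\nu\lambda_{x,\tau_c,t}\longrightarrow\sum_{w\in\Delta\backslash X_B(\Q)}\mathbf 1_{\{F^\chi\ge e^{\chi(\bq(w))}\}}\,\frac1{V_{\pi(w)}}\sum_{\eta\in\Delta\pi(w)}\omega_\eta.
\]
Grouping the terms according to $\eta$ gives \eqref{eq:limit}. This measure vanishes on $\{F^\chi<1\}$.

Every rational fiber of $\pi$ has a rational point. So the support of $\lambda_x$ contains the far end of every ray in $\pi_0^{-1}(\eta)$, for every rational $\eta$. Since $\pi_0$ is open, these rays are dense in $\mathcal O$. Hence $\lambda_x$ is non-zero, and its support is Zariski dense.

\emph{The essential exponent.} The inequality $\bq(v)\ge0$ gives $H_\chi(v)\gtrsim\operatorname{d}(x,v)^{-\chi(\bd)}$ on $X_B(\Q)$. So the essential exponent is at most $\tau_c$. Suppose that, for some $\beta<\tau_c$, the points with $\operatorname{d}(x,v)\le H_\chi(v)^{-\beta}$ lay on a hypersurface. Then $\lambda_x$ would be carried by the tangent cone of this hypersurface at $x$, which is impossible.

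\emph{The subcritical zoom.} Let $\chi=\varrho$ and $\tau<\tau_c$, so that $Q\to+\infty$. Summing Proposition~\ref{pr:global} as in the proof of Theorem~\ref{th:local}, we find that, as $q\to+\infty$,
\[
\frac1{c_Xq(\log q)^{r-1}}\sum_{\substack{w\in\Delta\backslash X_B(\Q)\\ e^{\varrho(\bq(w))}\le q}}\delta_w\longrightarrow du
\]
weakly on the compact space $\Delta\backslash X_B(\R)$.

Let $f\in\mathcal C_c(\mathcal O)$. The functions $w\mapsto\Theta_\varepsilon(w)(f)$ are uniformly bounded. By \eqref{eq:haar}, their integrals for $du$ tend to $\omega(f)$. By Proposition~\ref{pr:orbit}(2), they converge continuously at almost every point. So their integrals against measures converging weakly to $du$ have the same limit. Thus, as $\varepsilon\to0$ and $q\to+\infty$,
\[
\sum_{e^{\varrho(\bq(w))}\le q}\Theta_\varepsilon(w)(f)=c_Xq(\log q)^{r-1}(\omega(f)+o(1)).
\]
We may assume $f\ge0$. Split $f$ into pieces on whose supports $F^\varrho$ is nearly constant, and use \eqref{eq:condition}. Since $F^\varrho\,d\omega=dZ$, we obtain
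\[
\lambda_{x,\tau,t}(f)=c_X\varepsilon^{-\nu}Q(\log Q)^{r-1}\Big(\int f\,dZ+o(1)\Big).
\]
This is the formula in (2), because $\varepsilon^{-\nu}Q=e^{t(1-n\tau)}$ and $\log Q=t(1-\tau/\tau_c)$.

It remains to check that no mass accumulates near the complement of $\mathcal O$. For $R,\eta>0$, apply Lemma~\ref{lm:upper} to
\[
E=\big\{(\iota(\varepsilon Z),z)\in\hat X_B:\ \|Z\|\le R,\ \min_\alpha F_{\alpha,\varepsilon}(Z)\le\eta,\ \fl z\ge-C,\ \varrho(z)\le t\big\}.
\]
Since $\Omega$ is bounded and fixes $x$, the set $E^+$ is contained in a set of the same form, with $R$ and $\eta$ multiplied by constants and the bounds on $z$ relaxed by $O(1)$. So the number of points in $E$ is
\[
\lesssim\varepsilon^ne^tt^{r-1}\operatorname{Leb}\big\{\|Z\|\le CR:\min_\alpha F_{\alpha,\varepsilon}(Z)\le C\eta\big\}.
\]
The last factor tends to $0$ when $\varepsilon\to0$ and then $\eta\to0$. Hence (2) holds for all $f\in\mathcal C_c(T_xX)$.
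\end{proof}

\section{Concluding remarks and open problems}

\subsection*{Riemannian balls around irrational points}
When $\fu^-$ is not abelian, Theorem~\ref{th:local} concerns Carnot--Carathéodory balls, and we treat Riemannian balls in their optimal range only around rational points. Do the points with $\slope_1(v)\ge\tau t+\sqrt t$ equidistribute in every Riemannian ball of radius $e^{-\tau t}$, as long as $\tau<1/\varrho(\bd)$? Our method does not answer this, because such a ball is not comparable to the image of a fixed open set under an element of $G(\R)$.

\subsection*{Other varieties}
Theorem~\ref{th:local} has a geometric counterpart. The map sending a rational curve to its jet at a point is smooth at the curves that are sufficiently free, so these curves form a family of the expected dimension above every jet that they reach. This holds on any smooth variety. It would be interesting to know for which other Fano varieties the free rational points equidistribute in small balls, uniformly in the center.

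\begin{thebibliography}{BHW22}

\bibitem[Bor69]{Borel} A.~Borel, \emph{Introduction aux groupes arithmétiques}, Hermann, 1969.

\bibitem[BT65]{BT} A.~Borel and J.~Tits, Groupes réductifs, \emph{Publ. Math. IHÉS} 27 (1965).

\bibitem[BHW22]{BHW} T.~Browning, T.~Horesh and F.~Wilsch, Equidistribution and freeness on Grassmannians, \emph{Algebra Number Theory} 16 (2022); arXiv:2102.11552.

\bibitem[CT02]{CLT} A.~Chambert-Loir and Yu.~Tschinkel, On the distribution of points of bounded height on equivariant compactifications of vector groups, \emph{Invent. Math.} 148 (2002).

\bibitem[Di26]{Di} R.~Di, Effective joint equidistribution of subspaces of bounded height in rigid adelic spaces, arXiv:2608.30608.

\bibitem[FMT89]{FMT} J.~Franke, Yu.~Manin and Yu.~Tschinkel, Rational points of bounded height on Fano varieties, \emph{Invent. Math.} 95 (1989).

\bibitem[GT12]{GT} B.~Green and T.~Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012).

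\bibitem[Hua16]{Huang1} Z.~Huang, Distribution locale des points rationnels de hauteur bornée sur une surface de del Pezzo de degré 6, arXiv:1610.02542.

\bibitem[Hua18]{Huang3} Z.~Huang, Approximation diophantienne et distribution locale sur une surface torique II, arXiv:1805.03920.

\bibitem[HS25]{HS} Z.~Huang and N.~de Saxcé, Local distribution of rational points in flag varieties, arXiv:2510.09954.

\bibitem[HSS24]{HSS} Z.~Huang, D.~Schindler and A.~Shute, Optimal quantitative weak approximation for projective quadrics, arXiv:2405.05592; Quantitative strong approximation for quaternary quadratic forms, arXiv:2501.16766.

\bibitem[Kim19]{Kim} S.~Kim, Counting rational points on a Grassmannian, arXiv:1908.01245.

\bibitem[MS14]{MSG} A.~Mohammadi and A.~Salehi Golsefidy, Translate of horospheres and counting problems, \emph{Amer. J. Math.} 136 (2014).

\bibitem[Oes82]{Oesterle} J.~Oesterlé, Réduction modulo $p^n$ des sous-ensembles analytiques fermés de $\Z_p^N$, \emph{Invent. Math.} 66 (1982).

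\bibitem[Pag]{Pagelot} S.~Pagelot, unpublished notes on the local distribution of rational points; see the accounts in \cite{Huang1,Huang3}.

\bibitem[Pey95]{Peyre95} E.~Peyre, Hauteurs et mesures de Tamagawa sur les variétés de Fano, \emph{Duke Math. J.} 79 (1995).

\bibitem[Pey17]{Peyre17} E.~Peyre, Liberté et accumulation, \emph{Doc. Math.} 22 (2017).

\bibitem[Pey21]{Peyre21} E.~Peyre, Beyond heights: slopes and distribution of rational points, in Lecture Notes in Math. 2276, Springer, 2021; arXiv:1806.11437.

\bibitem[Shi20]{Shi} R.~Shi, Expanding cone and applications to homogeneous dynamics, \emph{Int. Math. Res. Not.} (2020); arXiv:1510.05256.

\bibitem[Thu93]{Thunder} J.~L.~Thunder, Asymptotic estimates for rational points of bounded height on flag varieties, \emph{Compositio Math.} 88 (1993).

\bibitem[YC04]{YC} Y.~Yomdin and G.~Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

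\end{thebibliography}

\end{document}
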